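\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[T1]{fontenc}

\newcommand{\un}{\mathbf{1}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Int}{\operatorname{Int}}
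\newcommand{\Ab}{\operatorname{Ab}}
\newcommand{\Ex}{\mathbf{Ex}^{\mathrm{rig}}}
\newcommand{\Rep}{\operatorname{\mathbf{Rep}}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\num}{\mathrm{num}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\by}{\xrightarrow}

\newcounter{spec}
\newenvironment{thlist}{\begin{list}{\rm{(\roman{spec})}}%
{\usecounter{spec}\labelwidth=20pt\itemindent=0pt\labelsep=10pt}}%
{\end{list}}

\numberwithin{equation}{section}
\newtheorem*{Th}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title[Rigid abelian tensor categories and fractions]{The universal rigid abelian tensor category as a category of fractions}
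\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the universal rigid abelian $\otimes$-category $T(\sC)$ of Barbieri-Viale and Kahn by explicit fractions. For every rigid $\sC$, this determines the kernel of $\sC\to T(\sC)$ and gives a necessary and sufficient condition for an abelian $\otimes$-envelope to exist. We then show that every integral $\otimes$-category of moderate growth has such an envelope. This extends theorems of O'Sullivan and Kahn to all characteristics, and O'Sullivan's also to categories without duals.
\end{abstract}
\maketitle

\section*{Introduction}

Barbieri-Viale and Kahn proved that a rigid additive $\otimes$-category $\sC$ has a universal $\otimes$-functor to a rigid abelian one, $T(\sC)$ \cite[Th. 5.1]{BVK}. They obtain $T(\sC)$ by dividing Freyd's free abelian category $\Ab(\sC)$ by the smallest Serre subcategory with certain properties. The construction does not tell which morphisms of $\sC$ survive, nor whether $T(\sC)$ is nonzero. Likewise, Coulembier's local abelian envelopes \cite{homker} classify the faithful functors from $\sC$ to tensor categories, leaving open when there is one.

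These questions were settled for $\Q$-linear Schur-finite categories by O'Sullivan \cite{os} and Kahn \cite{kahn}, by super Tannakian methods. In positive characteristic, envelopes have been built under splitting hypotheses or from minimal ideals, see \cite{BEO,coul,CEOP,CEO,newton}. In particular, Coulembier, Etingof, Ostrik and Pauwels characterise the full embeddings into an envelope all of whose objects are quotients of objects of $\sC$ \cite[Th. A]{CEOP}.

Here we first treat an arbitrary rigid $\sC$. For a morphism $f$ of $\sC$, the pairs $(g,\lambda)$ with $fgf=\lambda f$ form an object $U_f$ of $\Ab(\sC)$, and $\lambda$ defines a morphism $u_f:U_f\to\un$. The tensor powers of the $u_f$ turn out to be the only denominators needed to pass from $\Ab(\sC)$ to $T(\sC)$.

We then show that denominators can be found inside $\sC$ when it is \emph{moderate} (Definition \ref{dmod}). Over a field $k$, this condition holds as soon as, for each object $X$, one of the maps $k\fS_n\to\End(X^{\otimes n})$ is not injective. Our results are as follows.

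\begin{Th}
a) Let $\sC$ be rigid. A morphism $h$ of $\Ab(\sC)$ vanishes in $T(\sC)$ if and only if $u_f^{\otimes n}\otimes h=0$ for some $f$ and $n$, and every morphism of $T(\sC)$ is a fraction $a/u_f^{\otimes n}$ (Theorem \ref{main}).\\
b) A $\otimes$-category, rigid or not, embeds faithfully into a symmetric tensor category of moderate growth if and only if it is integral and moderate. It then has an abelian $\otimes$-envelope (Theorems \ref{tenv} and \ref{tnonrig}).\\
c) If $\sC$ is rigid and moderate, the kernel of $\sC\to T(\sC)$ consists exactly of the $\otimes$-nilpotent morphisms, and the connected quotients of $T(\sC)$ are the envelopes of the quotients of $\sC$ by its prime $\otimes$-ideals (Theorem \ref{tspec}).
\end{Th}

One might hope that the growth condition only serves to exclude nilpotent endomorphisms of nonzero trace, the obstruction of \cite[Ex. 5.4]{BVK}. This is false: Proposition \ref{pcounter} gives a category with no such endomorphism and no nontrivial $\otimes$-ideal, for which $T$ is zero. The criterion for an envelope which is valid in general is Corollary \ref{cenv}.

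In Section \ref{scomp} we deduce that, under a growth condition, faithfully prime tensor ideals are of abelian type in the sense of \cite{CEO}, even in braided categories. We also realise all nonzero T-prime ideals of $k\fS_\infty$ in tensor categories. Section \ref{smot} spells out a) for Chow motives.

\section{Notation and terminology}

All categories are essentially small. Following \cite{BVK}, $\otimes$-categories are additive and symmetric monoidal, $\otimes$-functors are additive and strong symmetric monoidal, and $2$-morphisms are $\otimes$-isomorphisms. We put $Z(\sC)=\End_\sC(\un)$. Rigid abelian $\otimes$-categories and exact $\otimes$-functors form the $2$-category $\Ex$. We call $\sA\in\Ex$ \emph{connected} if $Z(\sA)$ is a field. Such an $\sA$ has \emph{moderate growth} if, for each $X$, the length of $X^{\otimes n}$ is finite and at most exponential in $n$.

\begin{defn}
a) A nonzero $\otimes$-category $\sC$ is \emph{integral} if the tensor product of two nonzero morphisms is nonzero. A $\otimes$-ideal $P$ is \emph{prime} if $\sC/P$ is integral.\\
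b) A nonzero $\otimes$-category $\sC$, linear over a field $k$, is \emph{$k$-integral} if all maps $\sC(A,B)\otimes_k\sC(A',B')\to\sC(A\otimes A',B\otimes B')$ are injective.\\
c) An \emph{abelian $\otimes$-envelope} of $\sC$ is a faithful $\otimes$-functor $\sC\to E(\sC)$, with $E(\sC)$ connected, which for each connected $\sA$ induces an equivalence from exact $\otimes$-functors $E(\sC)\to\sA$ to faithful $\otimes$-functors $\sC\to\sA$.
\end{defn}

Part c) extends \cite[Def. 6.1]{BVK} to all $\otimes$-categories. Fullness is not required.

\begin{nota}
We omit associativity and unit constraints and often write $Ua$ for $1_U\otimes a$. For $u:U\to\un$ and $a:A\to B$, we constantly use
\[u\otimes a=a\circ(u\otimes1_A)=(u\otimes1_B)\circ Ua.\]
We put $\delta_u=u\otimes1_U-1_U\otimes u:U\otimes U\to U$.
\end{nota}

\section{Reminders on rigid abelian $\otimes$-categories and on $T(\sC)$}

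\begin{prop}\label{prem}
Let $\sA\in\Ex$.\\
a) The tensor product of $\sA$ is exact and $Z(\sA)$ is absolutely flat. Each $M\in\Spec Z(\sA)$ defines a connected Serre quotient $\sA_M$, and an exact $\otimes$-functor from $\sA$ to a connected category factors through exactly one $\sA_M$. For a morphism $h$, the set of $M$ such that $h\ne0$ in $\sA_M$ is open and closed, and is empty only if $h=0$.\\
b) $\sA$ is connected if and only if $\un$ is simple. In that case $\sA$ is $Z(\sA)$-integral, and exact $\otimes$-functors from $\sA$ to connected categories are faithful.\\
c) An epimorphism $u:U\to\un$ is a cokernel of $\delta_u$.
\end{prop}

\begin{proof}
For a) and b), see \cite[\S 2]{BVK}, \cite[\S 4]{kahn} and \cite[\S 1.2]{CEOP}. In c), we have $u\delta_u=0$, and $\delta_u$ maps $U\otimes\Ker u$ onto $\Ker u$.
\end{proof}

From now until the end of Section \ref{smain}, $\sC$ is a rigid $\otimes$-category. One builds $\Ab(\sC)$ by freely adjoining first kernels, then cokernels. The tensor product is extended left exactly at the first step and right exactly at the second \cite[\S 1]{BVHP}.

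\begin{lemma}\label{lab}
a) $\sC$ is a full $\otimes$-subcategory of $\Ab(\sC)$, whose tensor product is right exact. Every $X\in\sC$ is projective and injective in $\Ab(\sC)$, and $X\otimes-$ is exact.\\
b) For morphisms $d,d'$ of $\sC$, the object $\Ker d$ is projective and
\[\Ker d\otimes\Ker d'=\Ker(d\otimes1)\cap\Ker(1\otimes d').\]
c) Every object of $\Ab(\sC)$ is the cokernel of the morphism $\Ker(gf)\to\Ker g$ induced by $f$, for some $X\by{f}Y\by{g}Z$ in $\sC$.
\end{lemma}

\begin{proof}
Parts a) and b) come from the construction, together with two remarks. Injectivity follows from projectivity since $\Ab(\sC^{\mathrm{op}})\simeq\Ab(\sC)^{\mathrm{op}}$, and $X\otimes-$ has both adjoints since $X$ is dualisable.

By construction, any object is the cokernel of some $\Ker g_1\to\Ker g_0$, with $g_i:Y_i\to Z_i$ in $\sC$. By injectivity this morphism extends to $a:Y_1\to Y_0$. To get c), take $f=(a,g_1):Y_1\to Y_0\oplus Z_1$ and $g=g_0\oplus1_{Z_1}$.
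\end{proof}

A \emph{Serre $\otimes$-ideal} is a Serre subcategory stable under tensoring with any object. Let $\sI$ be the smallest Serre $\otimes$-ideal of $\Ab(\sC)$ which contains $\Ker(1_B\otimes i)$ for every object $B$ and every monomorphism $i$. By definition $T(\sC)=\Ab(\sC)/\sI$. By \cite[Th. 5.1]{BVK}, $T(\sC)$ lies in $\Ex$ and is universal for $\otimes$-functors from $\sC$ to objects of $\Ex$. Its quotients by Serre $\otimes$-ideals lie in $\Ex$ as well \cite[Prop. 3.5]{BVK}.

\section{Splittings and torsion}

\subsection{The universal splitting}
The following notion appears, in dual form, in \cite[\S 2.4]{CEOP}. It goes back to Deligne's local splitting of exact sequences \cite[\S 7]{del}.

\begin{defn}
Let $f:X\to Y$ be in $\sC$. A morphism $u:U\to\un$ of $\Ab(\sC)$ \emph{splits} $f$ if there is $f':U\otimes Y\to X$ such that
\begin{equation}\label{esplit}
f\circ f'\circ Uf=u\otimes f.
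\end{equation}
\end{defn}

If $u$ splits $f$, so does every morphism which factors through $u$, for instance $u\otimes v$ and $v\otimes u$ for $v:V\to\un$. If $u$ splits $f_1\oplus f_2$, it splits $f_1$ and $f_2$.

Let $\tilde f:\un\to Y\otimes X^\vee$ be adjoint to $f$. Put
\[V_f=(X\otimes Y^\vee)\oplus\un,\qquad d_f=(f\otimes f^\vee,-\tilde f):V_f\to Y\otimes X^\vee,\]
and let $\lambda:V_f\to\un$ be the projection. We define $U_f=\Ker d_f\in\Ab(\sC)$, and $u_f:U_f\to\un$ as the restriction of $\lambda$.

\begin{lemma}\label{luf}
a) $u$ splits $f$ if and only if it factors through $u_f$.\\
b) $u_f$ becomes an epimorphism in $T(\sC)$.
\end{lemma}

\begin{proof}
a) If $g:U\to X\otimes Y^\vee$ is adjoint to $f'$, then \eqref{esplit} reads $d_f\circ(g,u)=0$.

b) In $T(\sC)$, let $I=\IM f$. By exactness of the tensor product, $f\otimes f^\vee$ has image $I\otimes I^\vee$, and $\tilde f$ factors through the coevaluation of $I$. So $u_f$ is a pull-back of the epimorphism $X\otimes Y^\vee\to I\otimes I^\vee$.
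\end{proof}

\subsection{Torsion objects}
A class $S$ of morphisms of $\Ab(\sC)$ with target $\un$ is \emph{multiplicative} if it contains $1_\un$ and is stable under $\otimes$. We say that $u$ \emph{kills} $A$ if $u\otimes1_A=0$, and write $\sJ_S$ for the full subcategory of objects killed by some member of $S$.

\begin{prop}\label{ptors}
a) $\sJ_S$ is a Serre $\otimes$-ideal.\\
b) A morphism $h$ vanishes in $\Ab(\sC)/\sJ_S$ if and only if $u\otimes h=0$ for some $u\in S$.\\
c) For $u\in S$, every $u\otimes1_A$ is an epimorphism in $\Ab(\sC)/\sJ_S$.\\
d) For any $\alpha:A\to B$ in $\Ab(\sC)/\sJ_S$, there are $u\in S$ and $a:U\otimes A\to B$ in $\Ab(\sC)$ such that $\alpha\circ(u\otimes1_A)=a$.
\end{prop}

By c), the pair $(a,u)$ in d) determines $\alpha$. We write $\alpha=a/u$.

\begin{proof}
a) Let $0\to A'\by{i}A\by{\pi}A''\to0$ be exact. If $u$ kills $A$, it kills $A'$ because $i$ is mono, and $A''$ because $U\pi$ is epi. It also kills $A\otimes B\simeq B\otimes A$. Suppose that $u'$ kills $A'$ and $u''$ kills $A''$. Then $u''\otimes1_A=ir$ for some $r$, and
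\[u'\otimes u''\otimes1_A=i\circ(u'\otimes1_{A'})\circ U'r=0.\]

b) By right exactness, $u\otimes h=0$ if and only if $u$ kills $\IM h$.

c) The cokernel of $u\otimes1_A$ is killed by $u$.

d) There are $i:A'\hookrightarrow A$ and $\pi:B\to B/B'$, with $A/A'$ and $B'$ in $\sJ_S$, such that $\pi\alpha i$ comes from a morphism $\alpha'$ of $\Ab(\sC)$. Let $v:V\to\un$ in $S$ kill $A/A'$ and $B'$. Then $v\otimes1_A=ir$ and $v\otimes1_B=s\circ V\pi$ for suitable $r,s$, and $\pi s=v\otimes1_{B/B'}$. For $a=s\circ V(\alpha'r)$ we get
\[\pi a=v\otimes(\alpha'r)=\pi\alpha\circ(v\otimes v\otimes1_A).\]
As $\pi$ is invertible in the quotient, $u=v\otimes v$ works.
\end{proof}

\begin{prop}\label{pretr}
Suppose that every morphism of $\sC$ is split by a member of $S$.\\
a) For any $B\in\Ab(\sC)$ there are $u:U\to\un$ in $S$, an object $Y\in\sC$, and morphisms $a:U\otimes U\otimes B\to Y$ and $b:U\otimes Y\to B$ such that $b\circ Ua=u^{\otimes3}\otimes1_B$.\\
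b) We have $\sI\subseteq\sJ_S$.
\end{prop}

\begin{proof}
a) Take $f,g$ as in Lemma \ref{lab} c) and put $h=gf$. Let $\iota:K\to Y$ and $\kappa:L\to X$ be the kernels of $g$ and $h$. We have an exact sequence
\[L\by{f_0}K\by{\pi}B\to0,\qquad \iota f_0=f\kappa.\]
Choose $u\in S$ splitting $f$, $g$ and $h$, with $f',g',h'$ as in \eqref{esplit}. There are morphisms $r_K:U\otimes Y\to K$ and $r_L:U\otimes X\to L$ such that
\[\iota r_K=u\otimes1_Y-g'\circ Ug,\qquad \kappa r_L=u\otimes1_X-h'\circ Uh,\]
since the right hand sides are annihilated by $g$ and $h$ respectively. Note that $r_K\circ U\iota=u\otimes1_K$.

Put $e=f_0\circ r_L\circ Uf'\circ UU\iota:U\otimes U\otimes K\to K$. By \eqref{esplit},
\begin{align*}
\iota e\circ UUf_0&=f\circ(u\otimes1_X-h'\circ Uh)\circ U(f'\circ U(f\kappa))\\
&=u\otimes u\otimes f\kappa-fh'\circ U(u\otimes h\kappa)=u\otimes u\otimes\iota f_0.
\end{align*}
Hence $u\otimes u\otimes1_K-e$ vanishes on $U\otimes U\otimes L$. By right exactness it induces $a_0:U\otimes U\otimes B\to K$. Since $\pi e=0$, we have $\pi a_0=u\otimes u\otimes1_B$. With $a=\iota a_0$ and $b=\pi r_K$, we find $b\circ Ua=u\otimes\pi a_0=u^{\otimes3}\otimes1_B$.

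b) Let $i:A'\to A$ be mono, and let $\nu:N\to B\otimes A'$ be the kernel of $1_B\otimes i$. The morphism $\mu=(a\otimes1_{A'})\circ UU\nu$ satisfies $(1_Y\otimes i)\mu=0$. As $Y\otimes-$ is exact, $\mu=0$. Therefore $u^{\otimes3}\otimes\nu=(b\otimes1_{A'})\circ U\mu=0$, and $N\in\sJ_S$. We conclude by Proposition \ref{ptors} a).
\end{proof}

\section{Main theorem}\label{smain}

\begin{thm}\label{main}
Let $\sC$ be any rigid $\otimes$-category.\\
a) A morphism $h$ of $\Ab(\sC)$ vanishes in $T(\sC)$ if and only if $u_f^{\otimes n}\otimes h=0$ for some morphism $f$ of $\sC$ and some $n\ge0$. In particular, $\sI$ consists of the objects killed by some $u_f^{\otimes n}$.\\
b) The morphisms $A\to B$ of $T(\sC)$ are the fractions $a/u$, where $u=u_f^{\otimes n}$ and $a:U_f^{\otimes n}\otimes A\to B$ is any morphism of $\Ab(\sC)$ such that $a\circ(\delta_u\otimes1_A)$ satisfies the condition of a).\\
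c) A morphism $h:A\to B$ of $\sC$ vanishes in $T(\sC)$ if and only if there are morphisms $f,\xi_1,\dots,\xi_n$ of $\sC$ such that
\begin{equation}\label{ecert}
\lambda^{\otimes n}\otimes h=\sum_{i=1}^n\xi_i\circ\bigl(1_{V_f}^{\otimes(i-1)}\otimes d_f\otimes1_{V_f}^{\otimes(n-i)}\otimes1_A\bigr).
\end{equation}
\end{thm}

Part c) is a Nullstellensatz: $h$ must be a multilinear consequence of the equations $fg_if=f$ in unknowns $g_1,\dots,g_n$.

\begin{proof}
Let $S$ be the class of products $u_{f_1}\otimes\dots\otimes u_{f_n}$. By Lemma \ref{luf} a) and Proposition \ref{pretr} b), $\sI\subseteq\sJ_S$. If $u\in S$ kills $A$, then $u\otimes1_A$ is both zero and epi in $T(\sC)$ by Lemma \ref{luf} b), so $A\in\sI$. Thus $\sI=\sJ_S$.

For $f=\bigoplus f_i$, the morphism $u_f^{\otimes n}$ factors through $u_{f_1}\otimes\dots\otimes u_{f_n}$ by Lemma \ref{luf} a). So a) and b) follow from Propositions \ref{ptors} and \ref{prem} c).

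By Lemma \ref{lab} b), $U_f^{\otimes n}\otimes A$ is the kernel of the morphism $D$ of $\sC$ whose $n$ components are the brackets in \eqref{ecert}. Hence $u_f^{\otimes n}\otimes h=0$ means that $\lambda^{\otimes n}\otimes h$ vanishes on $\Ker D$. Since $B$ is injective, this means that it factors through $D$. This proves c).
\end{proof}

\begin{cor}\label{cenv}
Let $\Sigma$ be the multiplicative class generated by the $u_f$ and by the nonzero morphisms $U\to\un$ of $\sC$.\\
a) $\sC$ has a faithful $\otimes$-functor to a connected category if and only if it is integral and no $h\ne0$ satisfies an identity \eqref{ecert}.\\
b) $E(\sC)$ exists if and only if, in addition, for every morphism $d$ of $\sC$ and every $w:\Ker d\to\un$ in $\Ab(\sC)$, some $s\in\Sigma$ either satisfies $s\otimes w=0$ or factors through $w$. Then $E(\sC)=\Ab(\sC)/\sJ_\Sigma$.
\end{cor}

\begin{proof}
The category $\sE=\Ab(\sC)/\sJ_\Sigma$ is a quotient of $T(\sC)$. Let $F:\sC\to\sA$ be a $\otimes$-functor with $\sA$ connected. By rigidity and the simplicity of $\un$, $F$ is faithful if and only if it turns all nonzero $U\to\un$ into epimorphisms. By Lemma \ref{luf} b) and Proposition \ref{ptors} c), this holds if and only if the exact extension of $F$ vanishes on $\sJ_\Sigma$. So faithful $\otimes$-functors $\sC\to\sA$ correspond to exact $\otimes$-functors $\sE\to\sA$.

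a) By Proposition \ref{prem} a), there is such a functor if and only if $\sE\neq0$, that is, no member of $\Sigma$ is zero. By Theorem \ref{main}, this is the stated condition.

b) If $\sE$ is connected, it is an envelope. Conversely, if $E(\sC)$ exists, each $\sE\to\sE_M$ has the same kernel as $\sE\to E(\sC)$. Then there is only one $M$, and $\sE$ is connected. It remains to express that $\un$ is simple in $\sE$. By Lemma \ref{lab} c), its subobjects are the images of the morphisms $w$. Now $s$ kills $\IM w$ if and only if $s\otimes w=0$. It kills $\Coker w$ if and only if it factors through $\IM w$, or equivalently through $w$, its source being projective.
\end{proof}

The next statement is a version of the existence part of \cite[Th. A]{CEOP} without fullness.

\begin{cor}\label{csplit}
Suppose that $\sC$ is integral and that each of its morphisms is split by a nonzero morphism $U\to\un$ of $\sC$. Then $E(\sC)$ exists, and:\\
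a) Every object of $E(\sC)$ is the cokernel of a morphism of $\sC$.\\
b) For $X,Y\in\sC$, the morphisms $X\to Y$ of $E(\sC)$ are the fractions $a/u$, where $u:U\to\un$ and $a:U\otimes X\to Y$ are in $\sC$, $u\ne0$ and $a\circ(\delta_u\otimes1_X)=0$.\\
c) If $\sC$ is $k$-integral, then $Z(E(\sC))=k$.
\end{cor}

\begin{proof}
The nonzero morphisms $U\to\un$ of $\sC$ form a multiplicative class $S$. Let $\sE=\Ab(\sC)/\sJ_S$, a quotient of $T(\sC)$ by Proposition \ref{pretr} b). By Propositions \ref{ptors} and \ref{prem} c), $\sC\to\sE$ is faithful and b) holds for $\sE$.

The morphism $b$ of Proposition \ref{pretr} a) is epi in $\sE$, so every object of $\sE$ is a quotient of an object of $\sC$. It is therefore the cokernel of a fraction $a/u$ between objects of $\sC$, hence of $a$. This gives a).

In the same way, a nonzero subobject of $\un$ is the image of a nonzero morphism of $\sC$ with target $\un$. That morphism lies in $S$, so is epi. Thus $\sE$ is connected. Through each member of $\Sigma$ there factors a member of $S$, so $\sJ_\Sigma=\sJ_S$ and $\sE=E(\sC)$ by the previous proof.

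Finally, an endomorphism $a/u$ of $\un$ satisfies $u\otimes a=a\otimes u$. If $\sC$ is $k$-integral, this forces $a\in ku$.
\end{proof}

\section{Moderate categories}

\subsection{Growth}
For parallel morphisms $a_1,\dots,a_N$ of a $\otimes$-category, put
\[a_1\wedge\dots\wedge a_N=\sum_{\rho\in\fS_N}\sgn(\rho)\,a_{\rho(1)}\otimes\dots\otimes a_{\rho(N)}.\]

\begin{defn}\label{dmod}
An object $X$ is \emph{moderate} if, for some $n$, the wedge of the $n!$ permutations of the factors of $X^{\otimes n}$ is zero. A $\otimes$-category is moderate if all its objects are.
\end{defn}

This property of $X$ needs no ground field. It is preserved by $\otimes$-functors and reflected by faithful ones. In a $k$-linear category, let $r_X(n)$ be the rank of $k\fS_n\to\End(X^{\otimes n})$. The condition
\begin{equation}\label{efact}
r_X(d)<d!\quad\text{for some }d
\end{equation}
implies that $X$ is moderate, and is equivalent to it if the category is $k$-integral. For $k=\Q$, \eqref{efact} is Schur-finiteness.

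The next lemma is essentially known. The proof of a) is Latyshev's argument \cite{lat}; for the rest, compare \cite[\S 4]{CEOfrob} and \cite[\S 2]{sinf}.

\begin{lemma}\label{lgrowth}
a) If $r_X(d)<d!$, then $r_X(n)\le d^{2n}$ for all $n$.\\
b) Condition \eqref{efact} is stable under direct sums, tensor products and duals.\\
c) Let $\sA$ be connected and $k=Z(\sA)$. If $X\in\sA$ has a filtration with $\ell$ nonzero graded pieces, then $r_X(\ell)=\ell!$.\\
d) A connected category is moderate if and only if it has moderate growth.
\end{lemma}

\begin{proof}
a) After translating a relation, the order-reversing element of $\fS_d$ acts on $X^{\otimes d}$ as a combination of the other elements. So a permutation in $\fS_n$ with a decreasing subsequence of length $d$ acts as a combination of permutations obtained by rearranging that subsequence. These are lexicographically smaller. The image of $k\fS_n$ is thus spanned by the permutations with no such subsequence. Each of them is a union of fewer than $d$ increasing subsequences, and is determined by the resulting colourings of its positions and of its values.

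b) Use a), the relations $r_{X^\vee}=r_X$ and $r_{X\otimes Y}\le r_Xr_Y$, and the bound
\[r_{X\oplus Y}(n)\le\sum_i\binom ni^2r_X(i)\,r_Y(n-i)\]
given by the block decomposition of $(X\oplus Y)^{\otimes n}$.

c) Let $0=X_0\subset\dots\subset X_\ell=X$ be the filtration, and fix $\tau\in\fS_\ell$. The composite
\[\bigotimes_jX_j\to X^{\otimes\ell}\by{\sigma}X^{\otimes\ell}\to\bigotimes_jX/X_{\tau^{-1}(j)-1}\]
is zero unless $\sigma^{-1}(j)\ge\tau^{-1}(j)$ for all $j$, that is, unless $\sigma=\tau$. For $\sigma=\tau$ it is nonzero by integrality. So the $\sigma$ are linearly independent.

d) Suppose $r_X(d)<d!$. A filtration of $X^{\otimes m}$ as in c) gives $\ell!\le r_X(m\ell)\le d^{2m\ell}$, whence $\ell\le3d^{2m}$. Conversely, $r_X(n)\le\dim\End(X^{\otimes n})$ is at most the length of $(X\otimes X^\vee)^{\otimes n}$.
\end{proof}

\begin{lemma}\label{lrel}
If $X$ is a moderate object of a nonzero $\otimes$-category, there are an integer $n$ and parallel morphisms $t_\sigma$, not all zero, such that $\sum_{\sigma\in\fS_n}t_\sigma\otimes\sigma=0$, where $\sigma$ acts on $X^{\otimes n}$.
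\end{lemma}

\begin{proof}
Take a minimal family of permutations with zero wedge; it is nonempty since $1_\un\ne0$. Expand its wedge along the last tensor factor. Up to sign, the coefficients are wedges of smaller families, so they are nonzero.
\end{proof}

\subsection{Growth forces splitting}
Etingof and Penneys \cite{EP} used a relation among $n!$ braids to construct duals and to show that nilpotent endomorphisms have trace zero. We use such a relation to split arbitrary morphisms. For matrices over a commutative ring, the argument amounts to Cramer's rule.

\begin{prop}\label{pkey}
Let $\sC$ be a nonzero rigid $\otimes$-category. Any $f:X\to Y$ with $X$ moderate is split by a nonzero morphism $U\to\un$ of $\sC$.
\end{prop}

\begin{proof}
By Lemma \ref{lrel}, there is a relation
\begin{equation}\label{erel}
\sum_{\sigma\in\fS_n}t_\sigma\otimes(f^{\otimes n}\circ\sigma)=0
\end{equation}
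with parallel morphisms $t_\sigma$, not all zero. Choose one with $n$ minimal; then $n\ge1$. Let $c_i$ move the last factor to place $i$, keeping the others in order. Each $\sigma$ is uniquely of the form $c_i(\sigma'\otimes1)$ with $\sigma'\in\fS_{n-1}$. Fix $i$ such that some $t_{c_i(\sigma'\otimes1)}$ is nonzero. By minimality,
\[t=\sum_{\sigma'}t_{c_i(\sigma'\otimes1)}\otimes(f^{\otimes(n-1)}\circ\sigma')\]
is nonzero. Let $A$ and $B$ be its source and target.

Compose \eqref{erel} on the left with $1\otimes c_i^{-1}$. The terms with $\sigma(n)=i$ add up to $t\otimes f$. Every other term is $t_\sigma\otimes(f^{\otimes n}\circ\gamma)$ with $\gamma(n)=j\ne n$. By naturality, the $j$-th copy of $f$ can be moved through $\gamma$, so that it acts on the last factor of the source. The $n$-th copy still acts on the last factor of the target. Summing these terms, we obtain $\xi:A\otimes Y\to B\otimes X$ such that
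\[t\otimes f=(1_B\otimes f)\circ\xi\circ(1_A\otimes f).\]
Let $\epsilon:B^\vee\otimes B\to\un$ be the evaluation and $U=B^\vee\otimes A$. Then $u=\epsilon\circ(1\otimes t)$ is nonzero, and $f'=(\epsilon\otimes1_X)\circ(1\otimes\xi)$ satisfies \eqref{esplit}.
\end{proof}

\begin{thm}\label{tenv}
For a rigid $\otimes$-category $\sC$, the following are equivalent:
\begin{thlist}
\item $\sC$ has a faithful $\otimes$-functor to a connected category of moderate growth.
\item $\sC$ is integral and moderate.
\item $E(\sC)$ exists and has moderate growth.
\end{thlist}
When they hold, $E(\sC)$ is described by Corollary \ref{csplit}.
\end{thm}

\begin{proof}
(iii) $\Rightarrow$ (i) is clear, and (i) $\Rightarrow$ (ii) follows from Lemma \ref{lgrowth} d). Under (ii), Corollary \ref{csplit} applies by Proposition \ref{pkey}. In $E(\sC)$, the objects of $\sC$ satisfy \eqref{efact} over $Z(E(\sC))$, hence so do their quotients. Lemma \ref{lgrowth} d) now gives (iii).
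\end{proof}

\subsection{The structure of $T(\sC)$}
Let $\Spec^\otimes\sC$ be the set of prime $\otimes$-ideals of $\sC$. Its \emph{constructible topology} is generated by the sets $\{P\mid h\in P\}$ and their complements; it is Hausdorff.

\begin{thm}\label{tspec}
Let $\sC$ be rigid and moderate.\\
a) The map $M\mapsto P_M=\Ker(\sC\to T(\sC)_M)$ is a homeomorphism from $\Spec Z(T(\sC))$ onto $\Spec^\otimes\sC$ with its constructible topology, and $T(\sC)_M\simeq E(\sC/P_M)$.\\
b) The kernel of $\sC\to T(\sC)$ is the ideal of $\otimes$-nilpotent morphisms. In particular, $T(\sC)\ne0$ if $\sC\ne0$.
\end{thm}

\begin{proof}
a) Each $P_M$ is prime. For any prime $P$, Theorem \ref{tenv} provides $E(\sC/P)$. The induced functor $T(\sC)\to E(\sC/P)$ factors through a faithful $G:T(\sC)_{M(P)}\to E(\sC/P)$ for a unique $M(P)$. Thus $P_{M(P)}=P$.

If $P=P_M$, the faithful functor $\sC/P\to T(\sC)_M$ extends to an exact $H:E(\sC/P)\to T(\sC)_M$. By the universal property of $T(\sC)$, the projection $T(\sC)\to T(\sC)_M$ factors through $HG$. Hence $M=M(P)$ and $HG\simeq\Id$. The universal property of the envelope gives $GH\simeq\Id$.

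So $M\mapsto P_M$ is bijective. It is continuous by Proposition \ref{prem} a), with compact source and Hausdorff target.

b) By a) and Proposition \ref{prem} a), the kernel is the intersection of all primes. It contains the $\otimes$-nilpotent morphisms. If $h$ is not $\otimes$-nilpotent, let $P$ be maximal among the $\otimes$-ideals containing no $h^{\otimes n}$. For $a,b\notin P$, both $P+(a)$ and $P+(b)$ contain a power of $h$, hence so does $P+(a\otimes b)$. Thus $P$ is prime, and $h\notin P$.
\end{proof}

\begin{ex}
Theorem \ref{tspec} applies to $\Rep_K(G)$ for any affine group scheme $G$ over any field $K$; compare \cite[Ex. 7.10]{BVK}. It also applies to tilting modules of reductive groups in characteristic $p$.
\end{ex}

\section{Categories without duals}

\begin{thm}\label{tnonrig}
Conditions (i), (ii) and (iii) of Theorem \ref{tenv} are equivalent for every $\otimes$-category $\sC$. If they hold and $\sC$ is $k$-integral, then $Z(E(\sC))=k$.
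\end{thm}

The idea is that a relation as in Lemma \ref{lrel} defines a trace, up to a denominator. Given $p:A\to Z\otimes W$ and $q:Z\otimes W\to B$, put
\[\tau(a)=(q\otimes1_Y)\circ(1_Z\otimes a)\circ(p\otimes1_X)\quad\text{for }a:W\otimes X\to W\otimes Y.\]
This operation is additive, is natural in $X$ and $Y$, and commutes with tensoring by a morphism on the right. Write $c$ for the symmetry. A \emph{trace datum} for $W$ is a triple $(p,q,t)$, with $t:A\to B$ nonzero, such that
\begin{equation}\label{eyank}
\tau(c_{W,W})=t\otimes1_W.
\end{equation}

\begin{lemma}\label{ldatum}
a) A moderate object $W$ of a nonzero $\otimes$-category has a trace datum.\\
b) Let $(p,q,t)$ and $(p',q',t')$ be trace data for $W$ and $W'$. For $g:W\to W'$ and $a:W'\otimes X\to W\otimes Y$, we have
\begin{equation}\label{eslide}
t'\otimes\tau(a\circ(g\otimes1_X))=t\otimes\tau'((g\otimes1_Y)\circ a),
\end{equation}
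up to the symmetries exchanging $A$ with $A'$ and $B$ with $B'$.
\end{lemma}

\begin{proof}
a) Take a relation as in Lemma \ref{lrel} with $n$ minimal. After composing with a permutation, we may assume that $t_\sigma\ne0$ for some $\sigma$ fixing $n$. By minimality the relation reads
\[t\otimes1_W=-\sum_{\sigma(n)\ne n}t_\sigma\otimes\sigma,\qquad t\ne0.\]
Each term on the right has the form $\tau(c_{W,W})$. Indeed, take for $p$ the symmetry moving the factor $W$ of index $\sigma^{-1}(n)$ to the last place, and for $q$ the tensor product of $-t_\sigma$ with the appropriate permutation. A sum of such terms has the same form, with $Z$ replaced by a direct sum.

b) Consider $b=(c_{W',W}\otimes1_Y)\circ(g\otimes a):W\otimes W'\otimes X\to W\otimes W'\otimes Y$. By naturality and \eqref{eyank}, applying $\tau$ to its factor $W$ gives $t\otimes((g\otimes1_Y)\circ a)$. Likewise, applying $\tau'$ to its factor $W'$ gives $t'\otimes(a\circ(g\otimes1_X))$. The two operations involve different factors, so they commute. Applying both, in either order, gives \eqref{eslide}.
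\end{proof}

We also need O'Sullivan's fractional closure \cite[\S 3]{os}. An integral $\otimes$-category is \emph{fractionally closed} if it has the following property. Let $t:A\to B$ be nonzero, and let $h:A\otimes X\to B\otimes Y$ be such that $t\otimes h$ commutes with the symmetries exchanging the two copies of $A$ and the two copies of $B$. Then $h=t\otimes a$ for a unique $a$.

Any integral $\sC$ embeds faithfully in a fractionally closed integral category $\sC_\fr$ with the same objects. Each morphism $a$ of $\sC_\fr$ has a multiple $t\otimes a$ in $\sC$, with $t\neq0$ in $\sC$. Faithful $\otimes$-functors from $\sC$ to fractionally closed integral categories extend uniquely to $\sC_\fr$, and remain faithful. Connected categories are fractionally closed \cite[Prop. 2.5 c)]{BVK}.

\begin{proof}[Proof of Theorem \ref{tnonrig}]
Rigidity was used only for (ii) $\Rightarrow$ (iii), so assume (ii). If $\sC$ is $k$-integral then $Z(\sC_\fr)=k$, because $h\otimes t=t\otimes h$ forces $h\in kt$. We may therefore replace $\sC$ by $\sC_\fr$. Then $K=Z(\sC)$ is a field.

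1) \emph{$\sC$ is $K$-integral} (compare \cite[\S 3]{os}). Suppose $\sum_{i\le N}t_i\otimes a_i=0$ with the $a_i$ linearly independent. Then
\[\sum_{i<N}t_i\otimes(a_i\otimes a_N-a_N\otimes a_i)=0.\]
The brackets are independent, since $b\otimes a_N=a_N\otimes b$ implies $b\in Ka_N$. By induction $t_i=0$ for $i<N$, and then $t_N=0$ by integrality. In particular, all objects of $\sC$ satisfy \eqref{efact} over $K$.

2) \emph{$\sC$ is traced} in the sense of \cite{JSV}. Choose a trace datum for $W$. By \eqref{eslide} with $g=1_W$, for $a:W\otimes X\to W\otimes Y$ there is a unique $\Tr_W(a):X\to Y$ such that
\[t\otimes\Tr_W(a)=\tau(a),\]
and it does not depend on the datum. Naturality in $X,Y$ and compatibility with tensor products are inherited from $\tau$. Dinaturality in $W$ is \eqref{eslide}, and $\Tr_W(c_{W,W})=1_W$ is \eqref{eyank}. The trivial datum shows that $\Tr_\un$ is the identity. The tensor product of data for $W$ and $W'$ is a datum for $W\otimes W'$, which gives $\Tr_{W\otimes W'}=\Tr_{W'}\Tr_W$. These are all the axioms.

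3) By \cite[\S\S 4--5]{JSV} and \cite{HK}, $\sC$ embeds fully in a rigid symmetric monoidal category $\Int(\sC)$, which is universal for trace-preserving symmetric monoidal functors to rigid categories. Its objects are the $X\otimes X'^\vee$, its morphisms are given by
\[\Int(\sC)(X\otimes X'^\vee,Y\otimes Y'^\vee)=\sC(X\otimes Y',Y\otimes X'),\]
and their tensor product is that of $\sC$ up to symmetries. It is $K$-linear because the trace is. Its additive completion $\sR$ is rigid and $K$-integral, and is moderate by Lemma \ref{lgrowth} b). By Theorem \ref{tenv}, $E(\sR)$ exists, has moderate growth and satisfies $Z(E(\sR))=K$.

4) Let $F:\sC\to\sA$ be a faithful $\otimes$-functor with $\sA$ connected. It carries trace data to trace data. In $\sA$, coevaluation and evaluation form a datum with $t=1_\un$, which computes the usual partial trace. By \eqref{eslide}, $F$ preserves traces. So it extends to $\sR$, uniquely up to unique isomorphism, and the extension is faithful by the formula for morphisms in 3). Hence $E(\sR)$ is an envelope of $\sC$.
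\end{proof}

\section{The role of the growth hypothesis}

\begin{ex}
The bound \eqref{efact} is sharp, by a well-known example. Let $k$ have characteristic $p$, and let $\sC$ be the $k$-linear rigid $\otimes$-category freely generated by an object $X$ of dimension $x\in k\setminus\F_p$. It is $k$-integral and $\dim\End(X^{\otimes n})=n!$ for all $n$. If $\gamma$ is a $p$-cycle, the endomorphism $1-\gamma$ of $X^{\otimes p}$ is nilpotent of trace $x^p-x\ne0$. So $T(\sC)=0$ by \cite[Ex. 5.4]{BVK}.
\end{ex}

Traces of nilpotent endomorphisms are not the only obstruction. The following construction imitates the index of the unilateral shift.

\begin{prop}\label{pcounter}
There are rigid $\Q_p$-integral $\otimes$-categories $\sD$ and $\sD'$, with $Z(\sD)=Z(\sD')=\Q_p$, in which every nilpotent endomorphism has trace zero, and such that:\\
a) The only proper $\otimes$-ideal of $\sD$ is $0$, and $T(\sD)=0$.\\
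b) $\sD'$ has finite-dimensional Hom spaces and no faithful $\otimes$-functor to a connected category.
\end{prop}

\begin{proof}
a) Fix a nonprincipal ultrafilter on the natural numbers; all limits are taken along it. For a matrix $a$ over $\Q_p$, let $\|a\|$ be the largest absolute value of an entry. Then $\|ab\|\le\|a\|\,\|b\|$ and $\|a\otimes b\|=\|a\|\,\|b\|$.

The objects of $\sD$ are the sequences $(\Q_p^{n_j})_j$. Its morphisms are the bounded sequences of matrices, modulo those whose norm has limit $0$. Symmetries, evaluations and coevaluations have norm at most $1$, so $\sD$ is a rigid $\otimes$-category. By local compactness, $Z(\sD)=\Q_p$.

If $a:\un\to X$ is nonzero, picking a largest coordinate for each $j$ gives $b:X\to\un$ with $ba\ne0$. Hence a nonzero $\otimes$-ideal contains $1_\un$. It also follows that linearly independent $a_i:\un\to X$ admit $b_l$ with $b_la_i=\delta_{li}$, so $\sD$ is $\Q_p$-integral. For a square matrix $e$, each eigenvalue has absolute value at most $\|e^N\|^{1/N}$. The ultrametric inequality gives $|\tr e|\le\|e^N\|^{1/N}$, whatever the size of $e$. So nilpotent endomorphisms of $\sD$ have trace zero.

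Now let the $j$-th term of $X$ have basis $e_0,\dots,e_j$, and put $e_{-1}=e_{j+1}=0$. Define endomorphisms of $X$ by
\[fe_m=p^me_m,\qquad se_m=e_{m+1},\qquad s'e_m=e_{m-1}.\]
Let $i:\un\to X$ and $r:X\to\un$ be the vector $e_0$ and its coordinate function. In $\sD$ we have
\begin{equation}\label{eshift}
\begin{gathered}
fs=p\,sf,\qquad s'f=p\,fs',\qquad s'sf=f,\\
ss'=1-ir,\qquad fi=i,\qquad ri=1.
\end{gathered}
\end{equation}
The third relation holds because $p^j\to0$; the others hold for each $j$.

In $T(\sD)$, these relations show that $s$ and $s'$ preserve $I=\IM f$, and that $i$ factors through $I$. On $I$ we get $s's=1$ and $ss'=1-ir$. Taking traces gives $\dim I=\dim I-1$. Hence $T(\sD)=0$.

b) Consider the category of pairs $(A,m)\in\sD\times\Z$, where the morphisms $(A,m)\to(B,m')$ are all of $\sD(A,B)$ and have \emph{degree} $m'-m$. Take the $\Q_p$-linear rigid symmetric monoidal subcategory generated by $(X,0)$, $L=(\un,1)$ and the morphisms $f,s,s',i,r$ and $z=1_\un$, each placed in degree $1$. Let $\sD'$ be its additive completion.

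A morphism of degree $m$ is a combination of diagrams containing $m$ generators. Empty loops are scalars, so Hom spaces are finite-dimensional. The faithful functor $\sD'\to\sD$ gives the assertions on integrality and traces. A faithful $\otimes$-functor to a connected category would make $z:\un\to L$ invertible, both objects becoming simple. Dividing the other generators by $z$ would give \eqref{eshift} in that category, which we saw is impossible.
\end{proof}

\section{Comparisons and applications}\label{scomp}

\subsection{The work of O'Sullivan and Kahn}
For rigid $\Q$-linear Schur-finite categories, Theorems \ref{tenv} and \ref{tspec} recover the super Tannakian hulls of \cite[Th. 10.10]{os} and the description of $\Spec Z(T(\sC))$ in \cite{kahn}. The proofs above use neither fibre functors nor supergroups.

\subsection{Tensor ideals of abelian type}
Here a \emph{tensor category over $k$} is a $k$-linear rigid abelian monoidal category with $\End(\un)=k$ and objects of finite length. In \cite{CEO}, a tensor ideal is called \emph{faithfully prime} if the quotient is $k$-integral, and \emph{of abelian type} if it is the kernel of a $k$-linear monoidal functor to a tensor category over $k$. The second property implies the first. For symmetric Schur-finite categories in characteristic $0$, the converse is deduced there from O'Sullivan's theorem \cite[\S 2.2]{CEO}.

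\begin{thm}\label{tbraid}
Let $k$ be any field and $\sC$ a $k$-linear additive rigid braided category. Suppose that, for each $X$, there is $n$ such that the braids span a subspace of dimension $<n!$ in $\End(X^{\otimes n})$. Then every faithfully prime tensor ideal $P$ is of abelian type. More precisely, $\sC/P$ has a faithful braided functor to a braided tensor category over $k$ which satisfies a) and b) of Corollary \ref{csplit}.
\end{thm}

\begin{proof}
We may assume $P=0$. The tensor product of $\Ab(\sC)$ is defined without symmetry, and the braiding extends by naturality through both steps of the construction.

Lift $c_i$ to the positive braid which moves the last strand to place $i$, and lift $\sigma=c_i(\sigma'\otimes1)$ inductively. For some $n$, these $n!$ braids are linearly dependent on $X^{\otimes n}$. This gives a relation \eqref{erel}. The rest of the proof of Proposition \ref{pkey} uses only this factorisation and naturality. Hence every morphism is split by a member of the class $S$ of nonzero morphisms $U\to\un$ of $\sC$.

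The proofs of Propositions \ref{ptors} and \ref{pretr} use symmetry only through the natural isomorphism $A\otimes B\simeq B\otimes A$. The same is true of the proof in \cite[Prop. 3.2]{BVK} that the tensor product descends to an exact one on $\sE=\Ab(\sC)/\sJ_S$. As in Corollary \ref{csplit}, $\sC\to\sE$ is then faithful, a) and b) hold, $\un$ is simple and $\End(\un)=k$.

By a), an object of $\sE$ is the cokernel $Q$ of some $a:X\to Y$ in $\sC$. Put $N=\Ker a^\vee$. By exactness of the tensor product, the evaluation and coevaluation of $Y$ induce $N\otimes Q\to\un$ and $\un\to Q\otimes N$, which inherit the triangle identities. So $\sE$ is rigid. Finally, the proof of Lemma \ref{lgrowth} c) applies to our braids. It shows that the objects of $\sC$, and hence their quotients, have finite length.
\end{proof}

This covers all faithfully prime ideals of tilting modules for reductive groups in characteristic $p$, the problem which motivates \cite{CEO}. For quantum groups, the ideals of abelian type were classified through support varieties in \cite{CEO,natur}.

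According to \cite[\S 2.1]{CEO}, no faithfully prime ideal was known to fail to be of abelian type when nilpotent endomorphisms have trace zero. The zero ideal of the pseudo-abelian envelope of $\sD'$ in Proposition \ref{pcounter} is such an ideal, since it suffices to test symmetric functors (\emph{loc.\ cit.}).

\subsection{The quotient property}
It was conjectured in \cite[Conj. 2.2.2]{CEOP} that, when $\sC$ embeds fully in an envelope, every object of that envelope is a quotient of an object of $\sC$. Flake, Gruber and Heidersdorf found a counterexample without braiding, and asked for a symmetric one \cite{FGH}. By Theorem \ref{tenv}, there is no moderate symmetric counterexample.

We do not settle the question for categories which are not moderate. For those, uniqueness in Theorem \ref{tspec} a) can fail as well: the second Delannoy category has two local abelian envelopes \cite{CS}.

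\subsection{The infinite symmetric group}
Let $I$ be a nonzero proper ideal of $k\fS_\infty=\bigcup k\fS_n$, and put $I_n=I\cap k\fS_n$. Coulembier \cite{sinf} calls $I$ \emph{T-prime} if all maps
\[k\fS_m/I_m\otimes_kk\fS_n/I_n\to k\fS_{m+n}/I_{m+n}\]
are injective.

\begin{cor}
$I$ is T-prime if and only if there is an object $X$ in a symmetric tensor category of moderate growth over $k$ such that $I_n$ is the kernel of $k\fS_n\to\End(X^{\otimes n})$ for all $n$.
\end{cor}

\begin{proof}
``If'' is in \cite{sinf}, and follows from Proposition \ref{prem} b). Conversely, the $I_n$ define a $\otimes$-ideal of the free $k$-linear $\otimes$-category on one object. The quotient is $k$-integral, and is moderate by Lemma \ref{lgrowth} b). Apply Theorem \ref{tnonrig}.
\end{proof}

For $k$ algebraically closed of characteristic $p$, it is conjectured in \cite{sinf} that each T-prime ideal comes from an object of the category $\mathrm{Ver}_{p^\infty}$. By the corollary, this follows from \cite[Conj. 1.4]{BEO}.

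\section{Application to Chow motives}\label{smot}

Let $\sM_\rat(k)$ and $\sM_\num(k)$ be the categories of Chow motives and numerical motives over a field $k$, with rational coefficients, and put $T(k)=T(\sM_\rat(k))$. The condition that $Z(T(k))$ be a field lies between Voevodsky's smash nilpotence conjecture and the standard conjecture D \cite[\S 8]{BVK}. We decide none of these, but Theorem \ref{main} turns the middle one into a statement about algebraic cycles.

\begin{prop}
a) $Z(T(k))$ is a field if and only if every numerically trivial $h:\un\to M$ in $\sM_\rat(k)$ satisfies \eqref{ecert} for some correspondence $f$.\\
b) Voevodsky's conjecture holds if and only if one can always take $f=h$.
\end{prop}

\begin{proof}
a) If $Z(T(k))$ is a field, then $T(k)\simeq\sM_\num(k)$ by \cite[Th. 8.1]{BVK}, and Theorem \ref{main} c) applies to $h$. Conversely, the condition makes $\sM_\rat(k)\to T(k)$ factor through $\sM_\num(k)$. The latter is semisimple \cite{jannsen}, so $\sM_\num(k)\to T(k)$ is exact. By universality, the composite $T(k)\to\sM_\num(k)\to T(k)$ is isomorphic to the identity. Hence $Z(T(k))=\Q$.

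b) We show that $h$ is $\otimes$-nilpotent if and only if $u_h^{\otimes n}\otimes h=0$ for some $n$. As the source of $h$ is $\un$, \eqref{esplit} puts $u_h\otimes h$ in the $\otimes$-ideal generated by $h^{\otimes2}$. By induction, $u_h^{\otimes n}\otimes h$ lies in that generated by $h^{\otimes(n+1)}$, which gives one direction. For the other, $h^\vee:M^\vee\to\un$ splits $h$ by means of the evaluation, so it factors through $u_h$. Thus $u_h^{\otimes n}\otimes h=0$ implies $(h^\vee)^{\otimes n}\otimes h=0$, that is, $h^{\otimes(n+1)}=0$.
\end{proof}

\end{document}
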